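# The Gelfand–Kirillov bound for $p$-adic reductive groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathbf G$ be any connected reductive group over $\mathbb Q_p$. We prove that an admissible Banach representation of $\mathbf G(\mathbb Q_p)$ with an infinitesimal character has Gelfand–Kirillov dimension at most the dimension of the flag variety. The same bound holds for the mod $p$ fibre of any $p$-torsion-free family with an infinitesimal character. For $\mathrm{GL}_n(F)$ with $p\nmid 2n$, it follows that the mod $p$ representations obtained by patching have dimension exactly $[F:\mathbb Q_p]\,n(n-1)/2$, and that patching attaches a nonzero Banach representation to every local Galois representation. The proof turns the infinitesimal character into a nilpotent Higgs field on the Fargues–Fontaine curve.

## 1. Introduction

Let $\mathbf G$ be a connected reductive group over $\mathbb Q_p$ of dimension $d$, with Lie algebra $\mathfrak g$. Let $Z(\mathfrak g)$ be the centre of $U(\mathfrak g)$, let $K\subset \mathbf G(\mathbb Q_p)$ be a compact open subgroup, and put
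$$N=\text{the dimension of the flag variety of }\mathbf G_{\overline{\mathbb Q}_p}.$$
Let $L/\mathbb Q_p$ be a finite extension with residue field $\mathbb F$.

Dospinescu [Do] proved that the Banach representations in the $p$-adic Langlands correspondence for $\mathrm{GL}_2(\mathbb Q_p)$ have infinitesimal characters. Dospinescu, Paškūnas and Schraen [DPS1] extended this to many representations of global origin. For real groups, a Harish-Chandra module has Gelfand–Kirillov dimension at most $N$. We prove that an infinitesimal character forces the same bound in the $p$-adic and mod $p$ settings.

### 1.1. Definitions

Let $\overline M$ be a finitely generated $\mathbb F[[K]]$-module, and let $H\subset K$ be an open uniform subgroup. The *Gelfand–Kirillov dimension* $\dim\overline M$ is the Krull dimension of the graded module of $\overline M$ for the maximal ideal of $\mathbb F[[H]]$. It does not depend on $H$. The dimension of an admissible smooth representation is that of its dual. The dimension of an admissible Banach representation is that of the reduction of a $K$-stable unit ball.

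Let $(R,\mathfrak m)$ be a complete noetherian local $\mathcal O_L$-algebra with residue field $\mathbb F$, and let $R^{\rm rig}$ be the ring of functions on its rigid generic fibre. For a finitely generated $R[[K]]$-module $M$, put
$$M^{\rm an}=\bigl(R^{\rm rig}\,\widehat\otimes_L\, D(K,L)\bigr)\otimes_{R[[K]]}M,$$
where $D(K,L)$ is the algebra of locally analytic distributions. We say that $M$ *has an infinitesimal character* if $Z(\mathfrak g)$ acts on $M^{\rm an}$ through a homomorphism $\chi:Z(\mathfrak g)\to R^{\rm rig}$.

If $R=\mathcal O_L$, then $M^{\rm an}$ is dual to the locally analytic vectors $\Pi^{\rm an}$ of the Banach representation $\Pi$ dual to $M$, and this is the usual notion. For general $R$ it is the property established in [DPS1, §1.3 and §9] for patched modules, and for suitable localizations of the completed homology of Shimura curves, definite unitary groups and compact unitary Shimura varieties.

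### 1.2. Previous results

For an admissible Banach representation $\Pi$ with an infinitesimal character, the following was known.

- Schmidt and Strauch [SS], using [AW], proved $\dim\Pi\le 2N$ under restrictions on $p$ and $\mathbf G$.
- Dospinescu, Paškūnas and Schraen [DPS2] proved $\dim\Pi<2N$ when $N>0$. They asked for the optimal bound, and wrote that it is "maybe too optimistic" to conjecture that it is $N$.
- Sorgdrager [So] proved $\dim\Pi\le N$ for $\mathrm{GL}_2(F)$ and for quaternion units, when $p>2$. Zhao [Zh] proved equality in these cases for infinite-dimensional $\Pi$.

For mod $p$ Hecke eigenspaces, Gee and Newton [GN] showed that the bound $N$ would imply flatness of completed homology and "big $R=\mathbb T$" theorems. They noted that the bound was unknown even in defect $l_0=0$. It was proved for $\mathrm{GL}_2$ over unramified fields, under genericity hypotheses, by Breuil, Herzig, Hu, Morra and Schraen [BHHMS] and by Hu and Wang [HW]. To my knowledge, all later work establishing the bound also concerns groups of type $A_1$.

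### 1.3. Results

There is no restriction on $p$ or on $\mathbf G$ in the next three statements.

**Theorem A.** *Let $M$ be a finitely generated $R[[K]]$-module that is $p$-torsion-free and has an infinitesimal character. Then $\dim M/\mathfrak mM\le N$.*

**Theorem B.** *Let $\Pi\ne0$ be an admissible $L$-Banach representation of $K$. Suppose that $\Pi^{\rm an}$ is killed by an ideal of finite codimension in $Z(\mathfrak g)$. Let $\mathcal V\subset\mathfrak g^*$ be the associated variety of the annihilator of $\Pi^{\rm an}$ in $U(\mathfrak g)$. Then*
$$\dim\Pi\le\tfrac12\dim\mathcal V\le N.$$

This answers the question of [DPS2]. For quasi-split $\mathbf G$, principal series attain the bound $N$.

The next theorem concerns modules with the numerical properties produced by Taylor–Wiles patching. The dimension of a general $R[[K]]$-module is recalled in §6. For a closed point $y$ of $\operatorname{Spec}R[1/p]$ with corresponding prime $\mathfrak p_y\subset R$, put $\Pi_y=\operatorname{Hom}^{\rm cont}_{\mathcal O_L}(M/\mathfrak p_yM,L)$.

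**Theorem C.** *Let $S_\infty=\mathcal O_L[[z_1,\dots,z_h]]\to R$ be a local homomorphism, and let $\mathfrak a=(z_1,\dots,z_h)$. Let $M\neq0$ be an $R[[K]]$-module that is finitely generated and projective over $S_\infty[[K]]$ and has an infinitesimal character. Suppose that $\dim R\le 1+h+d-N$. Put $R_M=R/\operatorname{Ann}_RM$.*

1. *We have $\dim M/\mathfrak mM=N$. The ring $R_M$ is equidimensional of dimension $1+h+d-N$, and each of its systems of parameters is $M$-regular.*
2. *For every prime $\mathfrak p$ of $R_M$, we have $M\otimes_R k(\mathfrak p)\ne0$ and $\dim M/\mathfrak pM=N+\dim R_M/\mathfrak p$. For every closed point $y$ of $\operatorname{Spec}R_M[1/p]$, the representation $\Pi_y$ is nonzero of dimension $N$.*
3. *The image $\mathbb T$ of $R$ in $\operatorname{End}(M/\mathfrak aM)$ is equidimensional of dimension $1+d-N$. The map $R_M/\mathfrak aR_M\to\mathbb T$ has nilpotent kernel.*
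4. *If $R$ is regular, then $M$ is faithfully flat over $R$. In that case $R/\mathfrak aR=\mathbb T$, this ring is a complete intersection, and $M/\mathfrak aM$ is faithfully flat over it.*

**Corollary D.** *Let $F/\mathbb Q_p$ be any finite extension, let $p\nmid 2n$, and let $\bar r:\operatorname{Gal}_F\to\mathrm{GL}_n(\mathbb F)$ be any continuous representation, with $L$ sufficiently large. Let $M_\infty$ be the patched $R_\infty$-module attached to $\bar r$ in [CEGGPS]. Then Theorem C applies to $M_\infty$, with $N=[F:\mathbb Q_p]\,n(n-1)/2$. In particular:*

1. *The mod $p$ Hecke eigenspace $(M_\infty/\mathfrak mM_\infty)^\vee$ has Gelfand–Kirillov dimension exactly $N$.*
2. *For every lift $r$ of $\bar r$ to the integers of a finite extension of $L$, there is a closed point $y$ of $\operatorname{Spec}R_\infty[1/p]$ above $r$ such that $\Pi_y$ is nonzero of dimension $N$.*

The representations $\Pi_y$ are the candidates of [CEGGPS] for the $p$-adic local Langlands correspondence. We do not prove that they have finite length or that they depend only on $r$.

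### 1.4. Method

As $n\to\infty$, the elements $\exp(p^nx)$, for $x\in\mathfrak g$, commute up to ever smaller errors. Their action on $M$ therefore defines a seminorm on the commutative perfect ring $\mathbb F_p[\mathfrak g]$. This seminorm detects $\dim M/\mathfrak mM$, and its Gauss extension to Witt vectors is controlled by $M^{\rm an}$ (§§2–3).

A point of its spectrum gives a section of $\mathfrak g^*\otimes\mathcal O(1)$ on the Fargues–Fontaine curve. The infinitesimal character forces that section to be nilpotent. We then show that a nilpotent section depends on at most $N$ parameters (§§4–5).

Comparing $M/p$ with distribution modules at radii close to $1$ goes back to [AW], and was applied to Casimir elements in [So]. Gauss extensions of seminorms are studied in [Ke]. The parameter count is modelled on the theorem of Laumon and Ginzburg that the global nilpotent cone is Lagrangian [La, Gi], and on the Jacobian criterion of Fargues and Scholze [FS], although we use neither result. The passage from the bound to flatness follows [GN].

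## 2. A matrix model for $M$

### 2.1. Reformulation

Choose a local homomorphism $S=\mathbb Z_p[[y_1,\dots,y_s]]\to R$ that makes $R$ finite over $S$. If $R=\mathcal O_L$, take $s=0$.

Choose a lattice $\mathfrak h\subset\mathfrak g$ with $[\mathfrak h,\mathfrak h]\subset p^2\mathfrak h$, small enough that $H=\exp\mathfrak h$ is an open uniform subgroup of $K$. Put $H_j=\exp(p^j\mathfrak h)$. Let $x_1,\dots,x_d$ be a basis of $\mathfrak h$, and put $b_i=\exp(x_i)-1$.

Elements of $\Lambda=S[[H]]$ have unique expansions $\sum c_{\beta\alpha}y^\beta b^\alpha$ with $c_{\beta\alpha}\in\mathbb Z_p$, where $b^\alpha=b_1^{\alpha_1}\cdots b_d^{\alpha_d}$. The algebra $\mathcal D=S^{\rm rig}\widehat\otimes D(H,\mathbb Q_p)$ consists of such series with coefficients in $\mathbb Q_p$ that converge on the open unit polydisc. We use three standard facts [DDMS, Ch. 7], [ST, §4].

- If $\mathfrak n$ is the maximal ideal of $\mathbb F_p[[H]]$, then $\operatorname{gr}_{\mathfrak n}\mathbb F_p[[H]]=\mathbb F_p[X_1,\dots,X_d]$, where $X_i$ is the class of $b_i$.
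- For $\eta>0$ and $0<\epsilon<1$, the function
$$v_{\eta,\epsilon}\Bigl(\sum c_{\beta\alpha}y^\beta b^\alpha\Bigr)=\inf\bigl(v_p(c_{\beta\alpha})+\eta|\beta|+\epsilon|\alpha|\bigr)$$
on $\mathcal D$ satisfies $v_{\eta,\epsilon}(\lambda\mu)\ge v_{\eta,\epsilon}(\lambda)+v_{\eta,\epsilon}(\mu)$.
- An element $x\in\mathfrak h\subset\mathcal D$ equals the logarithm series evaluated at the group element $\exp(x)$.

Since $R^{\rm rig}=S^{\rm rig}\otimes_SR$, we have $M^{\rm an}=\mathcal D\otimes_\Lambda M$. The module $\overline M=M/(p,y_1,\dots,y_s)M$ has the same dimension as $M/\mathfrak mM$.

Call $P\in\operatorname{Sym}^k\mathfrak g$ a *relation symbol* if $M^{\rm an}$ is killed by an element
$$\sum_{|\alpha|\le k}c_\alpha x^\alpha\in S^{\rm rig}\otimes U(\mathfrak g)\tag{2.1}$$
such that $c_\alpha\in\mathbb Q_p$ for $|\alpha|=k$ and $P=\sum_{|\alpha|=k}c_\alpha x^\alpha$. Let $\mathcal V\subset\mathfrak g^*$ be the common zero locus of the relation symbols. It is a closed cone. It is stable under $H$, and hence under $\mathbf G$. Let $\mathcal N\subset\mathfrak g^*$ be the nilpotent cone, which has dimension $2N$.

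**Theorem 2.1.** *Let $M\ne0$ be a finitely generated $p$-torsion-free $\Lambda$-module with $\mathcal V\subset\mathcal N$. Then $\dim\overline M\le\frac12\dim\mathcal V$.*

This implies Theorems A and B. In both cases, every $z\in Z(\mathfrak g)$ satisfies a monic equation over $S^{\rm rig}$ on $M^{\rm an}$. Every homogeneous invariant polynomial of positive degree is the symbol of such a $z$, so a power of it is a relation symbol. These polynomials cut out $\mathcal N$, so $\mathcal V\subset\mathcal N$.

Sections 2–5 prove Theorem 2.1. Put $\delta=\dim\overline M$. After renumbering the $x_i$, we may assume that
$$\text{no nonzero element of }\mathbb F_p[X_1,\dots,X_\delta]\text{ kills }\operatorname{gr}_{\mathfrak n}\overline M.\tag{2.2}$$

### 2.2. One basis for all radii

Write $M=\Lambda^r/I$. A *monomial* is an element $m=y^\beta b^\alpha\mathbf e_j$ of $\Lambda^r$, and we put $\beta(m)=|\beta|$ and $\alpha(m)=|\alpha|$. Extend $v_{\eta,\epsilon}$ to $\Lambda^r$ by taking the minimum over the coordinates.

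**Lemma 2.2.** *There are a set $\mathcal B$ of monomials and numbers $\eta,\epsilon_0\in(0,1)$, with $1/\eta\in\mathbb Z$, such that:*

- *the map $\prod_{m\in\mathcal B}\mathbb Z_pm\to M$ is bijective;*
- *the resulting projection $\Lambda^r\to\prod_{m\in\mathcal B}\mathbb Z_pm$ does not decrease $v_{\eta',\epsilon}$, for any $\eta'\in\{\eta,2\eta\}$ and $0<\epsilon\le\epsilon_0$.*

*Proof.* This is a standard basis argument. Order the monomials first by $|\beta|$, then by $|\alpha|$, and then lexicographically by $(j,\beta,\alpha)$. For $f\in\Lambda^r\setminus p\Lambda^r$, let $\operatorname{in}(f)$ be the least monomial whose coefficient is a unit. Since $\operatorname{gr}_{\mathfrak n}\mathbb F_p[[H]]$ is commutative, left multiplication by $y^{\beta'}b^{\alpha'}$ adds $(\beta',\alpha')$ to the exponents of $\operatorname{in}(f)$.

Let $\mathcal B$ be the set of monomials not of the form $\operatorname{in}(f)$ with $f\in I$. By Dickson's lemma, there are finitely many $f_i\in I$ such that every monomial outside $\mathcal B$ is obtained from some $m_i=\operatorname{in}(f_i)$ by increasing exponents. Choose an integer $c\ge1$ that bounds all $\alpha(m_i)$ and $\beta(m_i)$. Put $\eta=1/(4c)$ and $\epsilon_0=\eta/c$.

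Let $v=v_{\eta',\epsilon}$ be as in the statement. We claim that $v(f_i)=v(m_i)$. A term of $f_i$ with coefficient divisible by $p$ has valuation at least $1$, and $v(m_i)\le 3/4$. A term with larger $|\beta|$ has valuation at least $\eta'\beta(m_i)+\eta\ge v(m_i)$. Every other term has the same $|\beta|$ and at least the same $|\alpha|$. This proves the claim.

For each monomial $m\notin\mathcal B$, we can therefore choose a left multiple $f_m$ of some $f_i$ such that $\operatorname{in}(f_m)=m$, the coefficient of $m$ is $1$, and $v(f_m)\ge v(m)$ for all the valuations $v$ considered. Define a continuous $\mathbb Z_p$-linear operator $\Theta$ on $\Lambda^r$ by
$$\Theta(m)=m\quad(m\in\mathcal B),\qquad \Theta(m)=m-f_m\quad(m\notin\mathcal B).$$
It does not decrease $v$. It is the identity modulo the closed submodule $I$.

For each real $a$, the operator $\Theta$ is nilpotent on the finite $p$-group
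$$\Lambda^r\Big/\Bigl(\{v>a\}+\prod_{\mathcal B}\mathbb Z_pm\Bigr),$$
because it is strictly triangular modulo $p$. Hence, for every $f$, the sequence $\Theta^kf$ converges to an element of $\prod_{\mathcal B}\mathbb Z_pm$. The limit is congruent to $f$ modulo $I$ and has valuation at least $v(f)$.

Finally, suppose that $0\neq f\in I\cap\prod_{\mathcal B}\mathbb Z_pm$. Since $M$ has no $p$-torsion, we may assume that $p\nmid f$. Then $\operatorname{in}(f)\in\mathcal B$, a contradiction. ∎

Each $\lambda\in\Lambda$ now has a matrix with entries in $\mathbb Z_p$, defined by $\lambda m'=\sum_m\lambda_{mm'}m$ in $M$. At the position $(m,m')$, write $\Delta\alpha=\alpha(m)-\alpha(m')$ and $\Delta\beta=\beta(m)-\beta(m')$. Lemma 2.2 gives
$$v_p(\lambda_{mm'})+\eta'\Delta\beta+\epsilon\Delta\alpha\ \ge\ v_{\eta',\epsilon}(\lambda)\ \ge\ 0\qquad(\eta'\in\{\eta,2\eta\},\ 0<\epsilon\le\epsilon_0).\tag{2.3}$$

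From now on, $n$ is large enough that $p^{-n}\le\epsilon_0/2$. Identify $M$ with $\prod_{\mathcal B}\mathbb Z_pm$, and let $\mathcal M_n$ be the completion of $M[1/p]$ for $v_{\eta,p^{-n}}$. It is a Banach space with orthogonal basis $\mathcal B$. The valuation corresponding to the operator norm on $\mathcal M_n$ is
$$\operatorname{val}_n(T)=\inf_{m,m'}\bigl(v_p(T_{mm'})+\eta\Delta\beta+p^{-n}\Delta\alpha\bigr).$$
By (2.3), the action of $\Lambda$ extends to $\mathcal D$, with $\operatorname{val}_n(\lambda)\ge v_{\eta,p^{-n}}(\lambda)$. The $\mathcal D$-linear map $M^{\rm an}\to\mathcal M_n$ has dense image. Hence every relation (2.1) holds on $\mathcal M_n$.

### 2.3. Principal parts

Call an entry of the matrix of $\lambda\in\Lambda$ *principal* if it is a unit and $\Delta\beta=0$. Let $\lambda^\circ$ be the matrix obtained by replacing all other entries by zero. Put
$$w(\lambda)=\inf\{\Delta\alpha:\ \lambda_{mm'}\text{ is principal}\}\in\mathbb Z_{\ge0}\cup\{\infty\},\qquad \kappa=\eta/2 .$$

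**Lemma 2.3.**

(a) *We have $\operatorname{val}_n(\lambda^\circ)=p^{-n}w(\lambda)$ and $\operatorname{val}_n(\lambda-\lambda^\circ)\ge\kappa$.*

(b) *The map $\lambda\mapsto(\lambda^\circ\bmod p)$ is a ring homomorphism. Consequently $w$ is defined on $\Lambda/p$, and*
$$w(\lambda+\mu)\ge\min(w(\lambda),w(\mu)),\qquad w(\lambda\mu)\ge w(\lambda)+w(\mu).$$

(c) *If $\lambda\in\mathfrak n^j$, then $w(\lambda)\ge j$. Equality holds if the class of $\lambda$ in $\mathfrak n^j/\mathfrak n^{j+1}$ does not kill $\operatorname{gr}_{\mathfrak n}\overline M$.*

*Proof.* For a nonzero entry, put $u=v_p(\lambda_{mm'})+\eta\Delta\beta\in\eta\mathbb Z$. Letting $\epsilon\to0$ in (2.3) with $\eta'=2\eta$ gives $2u\ge v_p(\lambda_{mm'})\ge0$. Thus $u=0$ exactly for the principal entries, and $u\ge\eta$ for the others. For $\epsilon\le\epsilon_0/2$, (2.3) also gives
$$u+\epsilon\Delta\alpha=\Bigl(1-\frac\epsilon{\epsilon_0}\Bigr)u+\frac\epsilon{\epsilon_0}(u+\epsilon_0\Delta\alpha)\ge \frac u2 .$$
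This proves (a).

Since $u\ge0$, every unit entry has $\Delta\beta\ge0$. So modulo $p$ our matrices are block triangular with respect to $\beta$, and $\lambda^\circ$ is the block diagonal part. This proves (b).

For (c), apply (2.3) to a lift $\sum_{|\alpha|\ge j}c_\alpha b^\alpha$ of $\lambda$ to get $w(\lambda)\ge j$. The module $\overline M$ is topologically spanned by the $m'\in\mathcal B$ with $\beta(m')=0$. For such $m'$, only principal entries contribute to the image of $\lambda m'$ in $\overline M$. So if $w(\lambda)>j$, then $\lambda\overline M\subset\mathfrak n^{j+1}\overline M$. The class of $\lambda$ then kills the degree zero part of $\operatorname{gr}_{\mathfrak n}\overline M$, which generates this module. ∎

## 3. The commutative limit

Let $A=\mathbb Z_p[\mathfrak g]$ be the group ring of the abstract additive group $\mathfrak g$, with basis $\langle x\rangle$ for $x\in\mathfrak g$. The ring $\overline A=A/p$ is perfect, since its Frobenius sends $\langle x\rangle$ to $\langle px\rangle$. So the $p$-adic completion of $A$ is the ring of Witt vectors $W(\overline A)$, and each $\langle x\rangle$ is a Teichmüller element.

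For $f=\sum c_x\langle x\rangle$ in $A[1/p]$ or in $\overline A$, and for $n$ large, put
$$f_{(n)}=\sum c_x\exp(p^nx).$$
This lies in $\mathbb Q_p[H]$ or $\mathbb F_p[H]$ respectively. For $j\ge0$, put $\ell_j(x)=p^{-j}(\langle p^jx\rangle-1)$.

**Lemma 3.1.**

(a) *If $j\ge0$ and $h\in H_{n+j}$, then $\operatorname{val}_n(h-1)\ge j+1$.*

(b) *If $x\in\mathfrak h$, then $\operatorname{val}_n\bigl(p^nx-\ell_j(x)_{(n)}\bigr)\ge j+1$ and $\operatorname{val}_n(p^nx)\ge1$.*

(c) *For $f,g\in A$ there is a constant $c$ such that, for large $n$, the element $(fg)_{(n)}-f_{(n)}g_{(n)}$ has $\operatorname{val}_n\ge n-c$, and its reduction modulo $p$ lies in $\mathfrak n^{p^{2n-c}}$.*

*Proof.* (a) Write $h=g^{p^{n+j}}$ with $g\in H$. We have $\operatorname{val}_n(g-1)\ge p^{-n}$. For $i\geq 1$, the term $\binom{p^{n+j}}i(g-1)^i$ therefore has valuation at least $n+j-v_p(i)+ip^{-n}$, which is at least $j+1$.

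(b) Put $h=\exp(p^{n+j}x)$, so that $p^nx=p^{-j}\log h$. The first term of this series is $\ell_j(x)_{(n)}$. By (a), the $i$-th term for $i\ge2$ has valuation at least $i(j+1)-v_p(i)-j\ge j+1$. The second assertion follows from (a) and the case $j=0$.

(c) In exponential coordinates, the group law agrees with addition up to second order. So $(fg)_{(n)}$ and $f_{(n)}g_{(n)}$ have the same image in $\mathbb Z_p[H/H_{2n-c}]$ for some $c$. Now apply (a), together with the fact that $h-1\in\mathfrak n^{p^j}$ for $h\in H_j$. ∎

Put $T_i=\langle x_i\rangle-1\in\overline A$.

**Proposition 3.2.** *For $f\in\overline A$, the limit*
$$\nu(f)=\lim_{n\to\infty}p^{-n}w(f_{(n)})\in[0,\infty]$$
*exists. The function $p^{-\nu}$ is a power-multiplicative non-archimedean seminorm on $\overline A$, and $\nu(T_i)\ge1$ for all $i$. If $Q$ is a nonzero polynomial over $\mathbb F_p$ in $\delta$ variables, whose lowest homogeneous part has degree $\operatorname{ord}Q$, then*
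$$\nu\bigl(Q(T_1,\dots,T_\delta)\bigr)=\operatorname{ord}Q.\tag{3.1}$$

*Proof.* Put $a_n=p^{-n}w(f_{(n)})$. We have $f_{(n+1)}=(f^p)_{(n)}$. Lemmas 2.3 and 3.1(c) therefore give $a_{n+1}\ge\min(a_n,p^{n-c})$ for some $c$. So $\min(a_n,p^{n-c})$ is eventually nondecreasing, and $a_n$ has a limit in $[0,\infty]$.

The same lemmas give $\nu(f+g)\ge\min(\nu(f),\nu(g))$, $\nu(fg)\ge\nu(f)+\nu(g)$ and $\nu(T_i)\ge1$. The identity $(f^p)_{(n)}=f_{(n+1)}$ gives $\nu(f^p)=p\nu(f)$, which implies power-multiplicativity.

Let $Q_j$ be the lowest homogeneous part of $Q$, of degree $j$. For large $n$, the element $Q(T)_{(n)}$ lies in $\mathfrak n^{jp^n}$ and has class $Q_j(X_1^{p^n},\dots,X_\delta^{p^n})$. By (2.2) and Lemma 2.3(c), $w(Q(T)_{(n)})=jp^n$. ∎

For $f=\sum_{i\gg-\infty}p^i[g_i]\in W(\overline A)[1/p]$, define
$$\tilde\nu(f)=\inf_i\bigl(i+\nu(g_i)\bigr).$$
The next proposition transfers information from characteristic zero to all the Witt coordinates at once.

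**Proposition 3.3.** *For every $f\in A[1/p]$,*
$$\limsup_{n\to\infty}\operatorname{val}_n(f_{(n)})\le\tilde\nu(f).$$

*Proof.* We may assume that $f=\sum_{i\ge0}p^i[g_i]$ lies in $A$ and that $\mu=\tilde\nu(f)$ is finite. Put $l=\lceil\mu\rceil$, and choose $i_0\le l$ with $\mu=i_0+\nu(g_{i_0})$. Let $\Sigma$ be the set of $i\le l$ with $\nu(g_i)<\infty$.

Choose $q=p^k$, with $k\ge l$, so large that
$$q\kappa\ge\mu+1\qquad\text{and}\qquad \nu(g_i)/q<\kappa/2\quad\text{for all }i\in\Sigma.$$
Let $h_i\in A$ lift $g_i^{1/q}$. Then $h_i^q\equiv[g_i]\bmod p^{k+1}$, so
$$f\equiv\sum_{i\le l}p^ih_i^q\pmod{p^{l+1}A}.$$
Put $\lambda_i=(h_i)_{(n)}$. In what follows $n\to\infty$, with all the choices above fixed. By Lemma 3.1(c),
$$\operatorname{val}_n\Bigl(f_{(n)}-\sum_{i\le l}p^i\lambda_i^q\Bigr)\ge\mu+1\qquad\text{for large }n.$$

By Lemma 2.3(a), $\operatorname{val}_n(\lambda_i^\circ)$ tends to $\nu(g_i)/q$, and $\operatorname{val}_n(\lambda_i-\lambda_i^\circ)\ge\kappa$. If $i\notin\Sigma$, it follows that $\operatorname{val}_n(\lambda_i^q)\ge q\kappa\ge\mu+1$ for large $n$. If $i\in\Sigma$, put $E_i=(\lambda_i^\circ)^q$. Expanding the $q$-th power gives
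$$\operatorname{val}_n(\lambda_i^q-E_i)\ge q\operatorname{val}_n(\lambda_i^\circ)+\kappa/2=\nu(g_i)+\kappa/2+o(1).$$
Hence, with $E=\sum_{i\in\Sigma}p^iE_i$,
$$\operatorname{val}_n(f_{(n)}-E)\ge\mu+\kappa/4\qquad\text{for large }n.\tag{3.2}$$

Each $E_i$ has entries in $\mathbb Z_p$. Its nonzero entries occur only at positions with
$$\Delta\beta=0\quad\text{and}\quad p^{-n}\Delta\alpha\ge qp^{-n}w(\lambda_i)=\nu(g_i)+o(1).$$
By Lemma 2.3(b), $E_{i_0}\equiv(\lambda_{i_0}^q)^\circ\bmod p$. By Lemma 3.1(c), $p^{-n}w(\lambda_{i_0}^q)$ tends to $\nu(g_{i_0})$. So $E_{i_0}$ has a unit entry at some position with
$$\Delta\beta=0\quad\text{and}\quad p^{-n}\Delta\alpha=\nu(g_{i_0})+o(1).$$

For $i<i_0$ we have $\nu(g_i)\ge\mu-i\ge\nu(g_{i_0})+1$, so $E_i$ vanishes at this position for large $n$. The terms with $i>i_0$ contribute multiples of $p^{i_0+1}$. So the entry of $E$ at this position has $p$-adic valuation exactly $i_0$, and $\operatorname{val}_n(E)\le\mu+o(1)$. Together with (3.2), this proves the proposition. ∎

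**Corollary 3.4.** *If $P$ is a relation symbol, then*
$$\tilde\nu\bigl(P(\ell_j(x_1),\dots,\ell_j(x_d))\bigr)\to\infty\qquad\text{as } j\to\infty.$$

*Proof.* We may assume that $P$ has coefficients in $\mathbb Z_p$. Multiplying (2.1) by $p^{nk}$ gives
$$\sum_{|\alpha|\le k}p^{n(k-|\alpha|)}c_\alpha\,(p^nx)^\alpha=0\qquad\text{on }\mathcal M_n.$$
The coefficients $c_\alpha$ involve only the variables $y$, and $\eta$ is fixed. So $\operatorname{val}_n(c_\alpha)$ is bounded below independently of $n$. By Lemma 3.1(b), the valuation of $\sum_{|\alpha|=k}c_\alpha(p^nx)^\alpha$ therefore tends to infinity with $n$.

Fix $j$, and put $f=P(\ell_j(x_1),\dots,\ell_j(x_d))$. Replacing each $p^nx_i$ by $\ell_j(x_i)_{(n)}$ changes the last sum by an operator of valuation at least $j+1$. By Lemma 3.1(c), the result differs from $f_{(n)}$ by an operator whose valuation tends to infinity. Thus $\operatorname{val}_n(f_{(n)})\ge j+1$ for large $n$. Proposition 3.3 gives $\tilde\nu(f)\ge j+1$. ∎

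## 4. Counting parameters on the Fargues–Fontaine curve

Let $C_0$ be the completed algebraic closure of $\mathbb F_p((t))$, with $t$ of valuation $1$. In this section a *field* is a complete algebraically closed real-valued extension $(C,v_C)$ of $C_0$. Embeddings are isometric and fix $C_0$.

Let $B_C$ be the completion of $W(\mathcal O_C)[1/p,1/[t]]$ for the Gauss valuations
$$\gamma_r\Bigl(\sum p^i[a_i]\Bigr)=\inf_i\bigl(v_C(a_i)+ri\bigr),\qquad r>0.$$
Then $|f|=p^{-\gamma_1(f)}$ is a multiplicative norm on $B_C$, preserved by embeddings of fields. We give tuples the maximum norm. Put
$$B_C^{(a)}=B_C^{\varphi=p^a},\qquad X_C=\operatorname{Proj}\bigoplus_{a\ge0}B_C^{(a)}.$$
We use the following facts from [FF, Chapters 1, 2, 4, 6 and 8].

**(F1)** The space $B_C^{(a)}$ is a $\mathbb Q_p$-Banach space for $|\cdot|$, and this norm defines the topology induced from $B_C$. The map $u\mapsto\log[u]$ is a bijection $1+\mathfrak m_C\to B_C^{(1)}$.

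**(F2)** The scheme $X_C$ is a connected Dedekind scheme whose closed points have degree one. Its line bundles are the $\mathcal O(a)$. We have $H^0(\mathcal O(a))=B_C^{(a)}$, $H^0(\mathcal O)=\mathbb Q_p$ and $H^1(\mathcal O)=0$. Every vector bundle is a direct sum of stable bundles $\mathcal O(\lambda)$ with $\lambda\in\mathbb Q$, and $\operatorname{Hom}(\mathcal O(\lambda),\mathcal O(\mu))=0$ for $\lambda>\mu$. An embedding $C\to C'$ induces a flat map $X_{C'}\to X_C$.

**(F3)** Each nonzero $\pi\in\mathfrak m_{C_0}$ defines a closed point $x_\pi\in X_C$, compatibly with pullback of divisors to larger fields. Infinitely many points arise in this way. A section $f\in B_C^{(a)}$ vanishes at $x_\pi$ if and only if $f\in(p-[\pi])B_C$. Every element of $B_C$ is congruent modulo $p-[\pi]$ to some $[z]$ with $z\in C$.

**(F4)** The completion $B_{C,[1,p]}$ for $\min(\gamma_1,\gamma_p)$ is a principal ideal domain, and $\operatorname{Spec}B_{C,[1,p]}\to X_C$ is faithfully flat.

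Submodules of finite free modules over a noetherian Banach algebra are closed. So (F4) implies:

**(F5)** If $\mathcal F'$ is a coherent subsheaf of a finite sum $\mathcal F$ of line bundles, then $H^0(\mathcal F')$ is closed in $H^0(\mathcal F)$.

We also use the fact that, for extensions $C,C'$ of a field $C_1$, the tensor product norm on $C\otimes_{C_1}C'$ is a multiplicative norm [BY]. It has two consequences. First, any countable family of extensions of a field embeds in a common extension. Second, $C\widehat\otimes_{C_1}C'$ is a domain, so its Berkovich spectrum is connected by Shilov's idempotent theorem [Be, §7.4].

**Proposition 4.1.** *Give the variables $Z_1,\dots,Z_m$ integer weights $a_1,\dots,a_m\ge0$. Let $F_1,\dots,F_l\in\mathbb Q_p[Z]$ be weighted homogeneous of degrees $k_1,\dots,k_l$. Let $\mathbf s=(s_j)\in\prod_jB_C^{(a_j)}$ be a common zero, and let $\mathcal T$ be the kernel of the Jacobian*
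$$J=\Bigl(\frac{\partial F_i}{\partial Z_j}(\mathbf s)\Bigr):\ \mathcal E=\bigoplus_j\mathcal O(a_j)\longrightarrow\bigoplus_i\mathcal O(k_i).$$
*Suppose that all slopes of $\mathcal T$ are nonnegative. Then there is a subfield $C_1\subset C$ such that:*

- *the residue field of $C_1$ has transcendence degree at most $\deg\mathcal T$ over $\mathbb F_p$;*
- *whenever $a_j=1$ and $s_j=\log[u]$ with $u\in1+\mathfrak m_C$, we have $u\in C_1$.*

*Proof.* Put $e=\deg\mathcal T$.

*Step 1: $e$ pointwise conditions make $\mathcal T$ trivial.* We construct subsheaves $\mathcal T=\mathcal T_0\supset\dots\supset\mathcal T_e$ with nonnegative slopes and $\deg\mathcal T_i=e-i$.

Suppose that $\mathcal T_{i-1}$ is constructed and $i\le e$. The sum $\mathcal T^+$ of its summands of positive slope is nonzero. Choose an index $j_i$ such that the projection $\mathcal T^+\to\mathcal O(a_{j_i})$ is nonzero. Choose a point $x_{\pi_i}$, different from the earlier ones, at which this projection is nonzero on the fibre. Let
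$$\mathcal T_i=\ker\bigl(\mathcal T_{i-1}\to\mathcal O(a_{j_i})|_{x_{\pi_i}}\bigr).$$
It has degree $e-i$ and does not contain $\mathcal T^+$.

Suppose that $\mathcal T_i$ has a negative slope. The sum $\mathcal S$ of its summands of nonnegative slope then has degree at least $e-i+1$, so $\deg(\mathcal T_{i-1}/\mathcal S)\le0$. The torsion-free quotient of $\mathcal T_{i-1}/\mathcal S$ has nonnegative slopes, and any nonzero torsion has positive degree. So $\mathcal T_{i-1}/\mathcal S$ is a trivial bundle. This forces $\mathcal T^+\subset\mathcal S\subset\mathcal T_i$, a contradiction. The construction is complete.

The bundle $\mathcal T_e$ has degree zero and nonnegative slopes, so it is trivial. Thus $V=H^0(X_C,\mathcal T_e)$ is finite-dimensional over $\mathbb Q_p$, and it does not change when $C$ is enlarged. In particular, the set $|V|$ of norms of its elements is countable.

Let $\mathcal E'\subset\mathcal E$ be the subsheaf of sections whose $j_i$-th coordinate vanishes at $x_{\pi_i}$ for every $i$. Then $\mathcal T_e=\ker(J|_{\mathcal E'})$. By (F3), choose $z_i\in C$ with
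$$s_{j_i}\equiv[z_i]\pmod{p-[\pi_i]}.\tag{4.1}$$
Let $C_1\subset C$ be the completed algebraic closure of $C_0(z_1,\dots,z_e)$. Its residue field has transcendence degree at most $e$ over $\mathbb F_p$.

*Step 2: nearby conjugates of $\mathbf s$ lie at distances in $|V|$.* Fix a field $C'\supset C$. We claim that there is $\rho_0>0$ with the following property: for every $C_1$-embedding $\tau:C\to C'$,
$$|\tau(\mathbf s)-\mathbf s|<\rho_0\quad\Longrightarrow\quad|\tau(\mathbf s)-\mathbf s|\in|V|.$$

Put $\mathbf h=\tau(\mathbf s)-\mathbf s$. By (4.1), $\mathbf h\in H^0(X_{C'},\mathcal E')$. Both $\mathbf s$ and $\mathbf s+\mathbf h$ are zeros of the $F_i$. So Taylor's formula gives $|J\mathbf h|\le c_1|\mathbf h|^2$ when $|\mathbf h|\le1$, with $c_1$ independent of $\tau$.

Since $H^1(X_{C'},\mathcal T_e)=0$, the map
$$J:H^0(X_{C'},\mathcal E')\to H^0(X_{C'},J\mathcal E')$$
is surjective, with kernel $V$. Both spaces are Banach spaces by (F5). By the open mapping theorem, there is $c_2$, independent of $\tau$, such that some $\mathbf v\in V$ satisfies
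$$|\mathbf h-\mathbf v|\le c_2|J\mathbf h|\le c_1c_2|\mathbf h|^2.$$
For small $|\mathbf h|$ this gives $|\mathbf h|=|\mathbf v|$, which proves the claim.

*Step 3: connectedness.* Let $\mathcal X$ be the Berkovich spectrum of $C\widehat\otimes_{C_1}C$. A point $\omega\in\mathcal X$ gives a field $C_\omega$ and two $C_1$-embeddings $\sigma_\omega,\tau_\omega:C\to C_\omega$. Put
$$\rho(\omega)=|\tau_\omega(\mathbf s)-\sigma_\omega(\mathbf s)|.$$

The function $\rho$ is continuous. To see this, note that embeddings are isometric and fix $p$ and $[t]$. By uniform approximation, it is then enough to treat a single element $f\in W(\mathcal O_C)$ in place of $\mathbf s$. The ring $\mathcal O_C\otimes_{\mathbb F_p}\mathcal O_C$ is perfect. In its Witt ring, write the difference of the two images of $f$ as $\sum p^i[c_i]$. The function in question is $\sup_ip^{-i}|c_i(\omega)|$, which is a uniform limit of continuous functions.

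The function $\rho$ vanishes at the point given by multiplication $C\widehat\otimes_{C_1}C\to C$. Suppose that it is not identically zero. Since $\mathcal X$ is connected, $\rho$ then takes all sufficiently small positive values. Choose points $\omega_k$ with $\rho(\omega_k)\to0$ and $\rho(\omega_k)\notin|V|$. View each $C_{\omega_k}$ as an extension of $C$ through $\sigma_{\omega_k}$, and embed all of them in one extension $C'$. The embeddings $\tau_{\omega_k}$ then contradict Step 2.

Hence $\rho=0$. If $s_j=\log[u]$, then by (F1) the element $u\otimes1-1\otimes u$ vanishes at every point of $\mathcal X$. The tensor product norm is one of these points. So $u\otimes1=1\otimes u$ in $C\otimes_{C_1}C$, and $u\in C_1$. ∎

## 5. Proof of Theorem 2.1

We may assume that $\delta\ge1$.

### 5.1. A nilpotent section with $\delta$ parameters

Consider the multiplicative valuations $\xi:\overline A\to[0,\infty]$ with $\xi\ge\nu$. They form a compact space, and $\nu(f)=\min_\xi\xi(f)$ because $p^{-\nu}$ is power-multiplicative [Be, Theorems 1.2.1 and 1.3.1].

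For a nonzero polynomial $Q$ as in (3.1), let $\mathcal Z_Q$ be the set of $\xi$ with $\xi(Q(T_1,\dots,T_\delta))=\operatorname{ord}Q$. It is closed, and it is nonempty by (3.1). Since $\operatorname{ord}$ is additive and $\xi\ge\nu$, we have $\mathcal Z_{QQ'}=\mathcal Z_Q\cap\mathcal Z_{Q'}$. By compactness, some $\xi$ lies in every $\mathcal Z_Q$. Fix such a $\xi$.

Take the fraction field of $\overline A/\xi^{-1}(\infty)$. Adjoin an indeterminate $t$, with the valuation $\sum a_it^i\mapsto\min(\xi(a_i)+i)$. Let $C$ be the completed algebraic closure, which we view as an extension of $C_0$. Let $u_i\in1+\mathfrak m_C$ be the image of $\langle x_i\rangle$. By the choice of $\xi$,
$$\text{the residues of }\ \frac{u_1-1}t,\dots,\frac{u_\delta-1}t\ \text{ are algebraically independent over }\mathbb F_p.\tag{5.1}$$

Define
$$\Xi\in\mathfrak g^*\otimes B_C^{(1)}=H^0(X_C,\mathfrak g^*\otimes\mathcal O(1))\qquad\text{by}\qquad\Xi(x_i)=\log[u_i].$$
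The homomorphism $\iota:W(\overline A)[1/p]\to B_C$ satisfies $\gamma_1(\iota f)\ge\tilde\nu(f)$. Moreover,
$$\iota(\ell_j(x_i))=p^{-j}\bigl([u_i]^{p^j}-1\bigr)\longrightarrow\log[u_i]\qquad(j\to\infty).$$
By Corollary 3.4, $P(\Xi)=0$ for every relation symbol $P$. So $\Xi$ takes values in the cone $\mathcal V\subset\mathcal N$.

### 5.2. Lifting to a resolution

Let $E$ be the function field of $X_C$. Trivializing $\mathcal O(1)$ at the generic point turns $\Xi$ into a point of $\mathcal V(E)$. Since $X_C$ is normal and $H^0(X_C,\mathcal O)=\mathbb Q_p$, the field $\mathbb Q_p$ is algebraically closed in $E$. So $E\otimes_{\mathbb Q_p}\overline{\mathbb Q}_p$ is a field. There are finitely many geometric nilpotent orbits, so our point lies in exactly one of them, say $\mathbb O$. This orbit is Galois stable and contained in $\mathcal V$. Write $\dim\mathbb O=2e$.

We recall the Jacobson–Morozov resolution of the closure of $\mathbb O$ (see [Pa]). Identify $\mathfrak g^*$ with $\mathfrak g$ by a nondegenerate invariant form $(\,,)$ over $\mathbb Q_p$. An $\mathfrak{sl}_2$-triple through $\zeta\in\mathbb O(\overline{\mathbb Q}_p)$ defines a grading of $\mathfrak g_{\overline{\mathbb Q}_p}$, and the filtration $\mathfrak g_{\ge i}$ depends only on $\zeta$. Let $\mathbf P$ be the parabolic subgroup with Lie algebra $\mathfrak g_{\ge0}$, and put $V_0=\bigwedge^{\dim\mathbf P}\mathfrak g$. Then
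$$Y=\mathbf G\times^{\mathbf P}\mathfrak g_{\ge2}\ \subset\ \mathfrak g\times\mathbf G/\mathbf P\ \subset\ \mathfrak g\times\mathbb P(V_0)$$
is a smooth closed subvariety of dimension $2e$, stable under scaling the first factor. It is the closure of the graph of the canonical map $\mathbb O\to\mathbb P(V_0)$. Hence it is defined over $\mathbb Q_p$.

On $\mathbf G\times\mathfrak g_{\ge2}$, with coordinates $(g,\zeta')$, consider the $1$-form $(\zeta',g^{-1}dg)$. It descends to $Y$, because it is $\mathbf P$-invariant and $\mathfrak g_{\ge2}\perp\mathfrak g_{\ge0}$. Its differential $\varpi$ is a regular $2$-form of weight $1$ for scaling. On the open orbit, $\varpi$ is the Kirillov–Kostant form up to sign. So $\varpi^e$ is a regular top form on $Y$, defined over $\mathbb Q_p$, of weight $e$, and nowhere zero on the open orbit.

Let $\widetilde Y\subset\mathfrak g\times(V_0\setminus\{0\})$ be the preimage of $Y$. It is smooth of dimension $2e+1$. If $\ell$ is a linear form on $V_0$, then $\varpi^e\wedge d\ell/\ell$ is a top form on the open set $\ell\neq0$ of $\widetilde Y$. These forms agree on overlaps, because a ratio of two linear forms is a function on $Y$. They glue to a regular top form $\Omega$ on $\widetilde Y$. It has weight $e$ for scaling $\mathfrak g$ and weight $0$ for scaling $V_0$.

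The generic point of $\Xi$ lifts to $Y(E)$. Since $X_C$ is a Dedekind scheme, the resulting map $\operatorname{Spec}E\to\mathbb P(V_0)$ extends to $X_C$. It is given by a nowhere vanishing section $\Upsilon$ of $V_0\otimes\mathcal O(a)$ for some $a\ge0$.

### 5.3. The degree of the tangent bundle

Let $F_1,\dots,F_l$ be bihomogeneous generators of the ideal of the closure of $\widetilde Y$ in $\mathfrak g\times V_0$. Give the coordinates on $\mathfrak g$ weight $1$, and those on $V_0$ weight $a$. Then $\mathbf s=(\Xi,\Upsilon)$ is a common zero of the $F_i$. Let $\mathcal T$ be the kernel of the Jacobian, as in Proposition 4.1.

A local trivialization of $\mathcal O(1)$ turns $\mathbf s$ into a map from an open subset of $X_C$ to $\widetilde Y$. Since $\widetilde Y$ is smooth, it identifies $\mathcal T$ with the pullback of the tangent bundle of $\widetilde Y$. A change of trivialization acts through $\mathbb G_m$ with weights $(1,a)$. We draw two conclusions.

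*The slopes of $\mathcal T$ are nonnegative.* Let $\mathbf G\times\mathbb G_m$ act on $\widetilde Y$, the second factor by scaling $V_0$. This action commutes with changes of trivialization, and it is transitive on the preimage of the open orbit. Differentiating gives a generically surjective map $(\mathfrak g\oplus\mathbb Q_p)\otimes\mathcal O\to\mathcal T$. By (F2), $\mathcal T$ has no summand of negative slope.

*The degree of $\mathcal T$ is at most $e$.* The form $\Omega$ has weight $e$, so it defines a map $\det\mathcal T\to\mathcal O(e)$. This map is nonzero at the generic point.

Proposition 4.1 now gives a field $C_1$ that contains $t,u_1,\dots,u_d$ and whose residue field has transcendence degree at most $e$. By (5.1),
$$\delta\le e=\tfrac12\dim\mathbb O\le\tfrac12\dim\mathcal V.$$
This proves Theorem 2.1, and with it Theorems A and B. ∎

## 6. Patched modules

### 6.1. Dimension theory

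Write $R$ as a quotient of a power series ring $R_0$ over $\mathcal O_L$. For a nonzero finitely generated $R[[K]]$-module $Q$, let $j(Q)$ be the least $i$ with $\operatorname{Ext}^i_{R_0[[H]]}(Q,R_0[[H]])\ne0$. Put
$$\dim Q=\dim R_0+d-j(Q).$$
Call $Q$ *Cohen–Macaulay* if only one of these Ext groups is nonzero. We use the following standard facts; see [GN, Appendix A].

**(D1)** Dimension and the Cohen–Macaulay property do not depend on $R_0$. They may be computed over $S'[[H]]$ for any power series ring $S'\to R$ such that $Q$ is finitely generated over $S'[[H]]$. If $\mathfrak mQ=0$, the dimension is that of §1.1.

**(D2)** The dimension of an extension is the maximum of the dimensions of its two terms. In particular, $\dim Q/\mathfrak b^jQ=\dim Q/\mathfrak bQ$ for every proper ideal $\mathfrak b\subset R$ and $j\ge1$. Every nonzero submodule of a Cohen–Macaulay module $Q$ has dimension $\dim Q$.

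**(D3)** For $a\in\mathfrak m$, we have $\dim Q/aQ\ge\dim Q-1$. If equality holds and $Q$ is Cohen–Macaulay, then $a$ is injective on $Q$, and $Q/aQ$ is Cohen–Macaulay.

We also use a consequence of the topological Nakayama lemma. Let $S'$ be a complete regular local ring with finite residue field, and let $Q$ be a profinite $S'$-module. If a regular system of parameters of $S'$ is $Q$-regular, then $Q$ is a product of copies of $S'$.

### 6.2. Proof of Theorem C

(1) The module $M$ is $p$-torsion-free. By (D1), it is Cohen–Macaulay of dimension $1+h+d$. Let $a_1,\dots,a_\rho$ be a system of parameters of $R_M$. Theorem A, (D2), (D3) and the bound on $\dim R$ give
$$N\ \ge\ \dim M/\mathfrak mM\ =\ \dim M/(a_1,\dots,a_\rho)M\ \ge\ 1+h+d-\rho\ \ge\ N.$$
So equality holds throughout, and each $a_i$ lowers the dimension by exactly one. By (D3), the sequence is $M$-regular, and each $M/(a_1,\dots,a_i)M$ is Cohen–Macaulay.

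The ring $R_M$ is flat over $\mathcal O_L$. So it is finite over a subring $S'$ that is a power series ring over $\mathcal O_L$ of dimension $\rho$. By what we have just shown, $M$ is a product of copies of $S'$. Hence $R_M\subset\operatorname{End}_{S'}(M)$ is torsion-free over $S'$, and is therefore equidimensional.

(2) We first use an argument from Hochster's theory of solid modules [Ho]. An $S'$-linear map $\ell:M\to S'$ gives an $R_M$-linear map
$$M\to\operatorname{Hom}_{S'}(R_M,S'),\qquad m\mapsto\bigl(r\mapsto\ell(rm)\bigr).$$
Its image $Q_\ell$ is a finitely generated $R_M$-module, with annihilator $I_\ell=\{r:\ell(rM)=0\}$. The maps $\ell$ separate the points of $M$, so $\bigcap_\ell I_\ell=0$. Each $R_M/I_\ell$ is torsion-free over $S'$, and $R_M$ has finite rank. So finitely many of the $I_\ell$ already intersect in zero.

A prime $\mathfrak p$ of $R_M$ therefore contains some $I_\ell$. By Nakayama's lemma, $Q_\ell\otimes k(\mathfrak p)\ne0$. Hence $M\otimes k(\mathfrak p)\ne0$.

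Let $c$ be the height of $\mathfrak p\cap S'$, so that $\dim R_M/\mathfrak p=\rho-c$. Choose $a_1,\dots,a_c\in\mathfrak p\cap S'$ forming part of a system of parameters. By (1), $M'=M/(a_1,\dots,a_c)M$ is Cohen–Macaulay of dimension $N+\rho-c$.

The prime $\mathfrak p$ is minimal over $(a_1,\dots,a_c)R_M$. So there are $b\notin\mathfrak p$ and $j\ge1$ with $b\,\mathfrak p^j\subset(a_1,\dots,a_c)R_M$. The submodule $bM'$ is nonzero, because $M'\otimes k(\mathfrak p)\neq0$. It is also a quotient of $M/\mathfrak p^jM$. By (D2),
$$\dim M'\ \ge\ \dim M/\mathfrak pM\ =\ \dim M/\mathfrak p^jM\ \ge\ \dim bM'\ =\ \dim M'.$$
This proves the dimension formula.

Now take $\mathfrak p=\mathfrak p_y$. The module $M_y=M/\mathfrak p_yM$ is finitely generated over $\mathcal O_L[[K]]$ and has dimension $N+1$, while each $M_y/p^j$ has dimension $N$. The $p$-power torsion of $M_y$ embeds in $M_y/p^j$ for large $j$. So the torsion-free quotient of $M_y$ has dimension $N+1$. Its reduction modulo $p$ has dimension $N$, by (D2) and (D3). Thus $\Pi_y$ is nonzero of dimension $N$.

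(3) Let $\mathfrak p$ be a prime of $R_M$ containing $\mathfrak a$. Since $M\otimes k(\mathfrak p)\ne0$, the prime $\mathfrak p$ contains the annihilator of $M/\mathfrak aM$. So the kernel of $R_M/\mathfrak aR_M\to\mathbb T$ is nilpotent. Moreover,
$$N+\dim R_M/\mathfrak p=\dim M/\mathfrak pM\le\dim M/\mathfrak aM=1+d.$$
So every component of $R_M/\mathfrak aR_M$ has dimension at most $1+d-N$. The opposite inequality follows from Krull's height theorem, since $R_M$ is equidimensional and catenary.

(4) If $R$ is regular, it is a domain, and (1) forces $R=R_M$. A regular system of parameters is $M$-regular. So $M$ is a nonzero product of copies of $R$, and is faithfully flat. By base change, $M/\mathfrak aM$ is faithfully flat over $R/\mathfrak aR$, and hence faithful. Finally, $\dim R/\mathfrak aR=\dim R-h$ by (3), so $R/\mathfrak aR$ is a complete intersection. ∎

### 6.3. Proof of Corollary D

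Take $\mathbf G=\operatorname{Res}_{F/\mathbb Q_p}\mathrm{GL}_n$ and $K=\mathrm{GL}_n(\mathcal O_F)$. We use the following published results.

- The construction of [CEGGPS, §2] requires a potentially diagonalizable lift of $\bar r$ of regular weight. Such a lift always exists [EG].
- The module $M_\infty$ is nonzero, finitely generated and projective over $S_\infty[[K]]$. The quotient $M_\infty/\mathfrak aM_\infty$ is the localized completed homology of a definite unitary group [CEGGPS, Proposition 2.10 and Corollary 2.11].
- We have $R_\infty=R^\square_{\bar r}\widehat\otimes_{\mathcal O_L}R'$, where $R^\square_{\bar r}$ is the framed deformation ring of $\bar r$ and $R'$ is flat over $\mathcal O_L$ of relative dimension $h-n^2-N$ [CEGGPS, §2].
- The ring $R^\square_{\bar r}$ is flat over $\mathcal O_L$ of relative dimension $n^2+d$, and it acts faithfully on $M_\infty$ [BIP, Theorem 1.1 and §6].
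- The module $M_\infty$ has an infinitesimal character in the sense of §1.1 [DPS1, §1.3 and §9].

Thus $\dim R_\infty=1+h+d-N$, and Theorem C applies. This gives the first assertion.

For the second, enlarge $L$ so that the irreducible components of $\operatorname{Spec}R_\infty$ are the products of a component of $\operatorname{Spec}R^\square_{\bar r}$ and a component of $\operatorname{Spec}R'$ [BLGHT, Lemma 3.3]. By Theorem C(1), the closed subset defined by $\operatorname{Ann}M_\infty$ is a union of such products. Since $R^\square_{\bar r}$ acts faithfully, each of its components occurs as a first factor.

Given $r$, choose one of these products whose first factor contains $r$. Choose any closed point $r'$ of the generic fibre of the second factor. Theorem C(2) applies to any point $y$ above $(r,r')$. ∎
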